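\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vu}{{\bf u}}
\newcommand{\vB}{{\bf B}}
\newcommand{\vn}{{\bf n}}
\newcommand{\Div}{{\rm div}\,}
\newcommand{\Curl}{{\bf curl}\,}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}

\begin{document}

\title{Non-uniqueness of weak solutions in compressible magnetohydrodynamics}
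\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a viscous, compressible, heat conducting and resistive fluid in a bounded domain, with no external force. We show that the weak solutions on which the large data theory is built are not determined by their data. For a perfect gas with Spitzer's resistivity, uniqueness fails for an open set of piecewise smooth data containing a current sheet. A uniform gas at rest with a magnetic flux ring can even give rise to an infinite-dimensional family of solutions. For a general fluid whose diffusivities are not equal, such a family arises from arbitrarily small data after an arbitrarily small uniform change of the resistivity or of the viscosity. In particular, uniqueness also fails for the Navier--Stokes--Fourier system. All these solutions are bounded, stay away from vacuum, are strong for positive times, and satisfy the energy and entropy balances as equalities.
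\end{abstract}

\section{Introduction}

An electric current heats the plasma that carries it, and a hotter plasma is a better conductor. The current therefore gathers where the temperature is already high. This feedback is a familiar source of instability. We show that across a discontinuity of the magnetic field it acts so fast that the equations of motion cease to determine the future of the fluid.

The density $\vr$, velocity $\vu$, magnetic field $\vB$ and temperature $\vt$ obey the equations of \emph{compressible magnetohydrodynamics (MHD)}:
\begin{align}
\partial_t\vr+\Div(\vr\vu)&=0, \label{e1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p(\vr,\vt)&=\Div\mathbb S+\Curl\vB\times\vB, \label{e2}\\
\partial_t\vB+\Curl(\vB\times\vu)+\Curl(\zeta(\vt)\Curl\vB)&=0,\qquad \Div\vB=0, \label{e3}\\
\partial_t(\vr e)+\Div(\vr e\vu)-\Div(\kappa(\vt)\nabla\vt)&=\mathbb S:\nabla\vu+\zeta(\vt)|\Curl\vB|^2-p\,\Div\vu. \label{e4}
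\end{align}
Here $e=e(\vr,\vt)$ is the internal energy and
\[
\mathbb S=\mu(\vt)\Big(\nabla\vu+\nabla^t\vu-\tfrac23\Div\vu\,\mathbb I\Big)+\eta(\vt)\Div\vu\,\mathbb I .
\]
For $\vB=0$ this is the Navier--Stokes--Fourier system. The fluid fills an arbitrary smooth bounded domain $\Omega\subset R^3$, and
\begin{equation}\label{bc}
\vu=0,\qquad \vt=\vt_B,\qquad \vB\times\vn=0\qquad\text{on }\partial\Omega,
\end{equation}
where $\vt_B$ is a positive constant.

\subsection{The uniqueness problem}

For large data, global solutions are known only in a weak sense, see Ducomet and Feireisl \cite{DF} and Feireisl, Gwiazda, Kwon and \'Swierczewska-Gwiazda \cite{FGKS}. A weak solution coincides with a sufficiently regular one as long as the latter exists \cite{FN,FGKS}. Beyond that, uniqueness has remained open, and this shapes the whole theory of long time behaviour. B\v rezina and Feireisl \cite{BF} prove that the MHD system is dissipative and asymptotically compact, but for lack of uniqueness their attractor has to be a set of trajectories. The recent work on stability, turbulence and numerical approximation \cite{FLS,FLSY1,FLSY2} is set in the same class of solutions.

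Uniqueness is known for some discontinuous data, see Hoff \cite{Hoff} for barotropic flows and Wang, Yu and Zhang \cite{WYZ} for small $BV$ data in one dimension. Non-uniqueness has been obtained by convex integration when viscosity is absent or weakened, see Chiodaroli, De Lellis and Kreml \cite{CDK}, Chiodaroli, Feireisl and Kreml \cite{CFK}, and Li, Qu, Zeng and Zhang \cite{LQZZ}. For the incompressible Navier--Stokes equations, Jia and \v Sver\'ak \cite{JS} proposed to derive non-uniqueness from the instability of a self-similar flow. Albritton, Bru\'e and Colombo \cite{ABC}, building on Vishik \cite{Vi}, did so with a singular force. Hou, Wang and Yang \cite{HWY} have announced a computer assisted proof without force, for unbounded data. We know of no earlier example for the full system \eqref{e1}--\eqref{e4} or for the Navier--Stokes--Fourier system.

\subsection{A flux ring: an example from plasma physics}

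Consider a perfect gas with Spitzer's laws \cite{Sp},
\begin{equation}\label{spitzer}
\zeta=\zeta_0\vt^{-3/2},\qquad \kappa=\kappa_0\vt^{5/2}.
\end{equation}
Let $\Omega^-\Subset\Omega$ be a solid torus of revolution, and let ${\bf e}_\varphi$ be the azimuthal unit vector about its axis. Prescribe
\begin{equation}\label{ring}
\vr_0=\bar\vr,\qquad \vt_0=\vt_B,\qquad \vu_0=0,\qquad \vB_0=j\,1_{\Omega^-}{\bf e}_\varphi .
\end{equation}
We prove that for all large $\bar\vr$, and for an open set of constants $(\vt_B,j)$, these data have a ``cold'' solution and a ``hot'' one. In the hot solution, a thin layer around $\partial\Omega^-$ is instantly heated to many times the initial temperature. The hot solution belongs to a family of solutions, all with the data \eqref{ring}, that is indexed by an arbitrary smooth function on $\partial\Omega^-$.

The mechanism is not inertial. At distance $\sqrt t$ from the discontinuity, convection, pressure and the Lorentz force are of lower order. What remains is a one-dimensional parabolic system for the field and the temperature, and we show that its Riemann problem has several self-similar solutions.

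Several ingredients have well known antecedents. Thermal feedback produces multiple steady shear flows, see Joseph \cite{Jo}, and the superheating instability of plasmas, see Kadomtsev \cite{Ka}. Non-uniqueness through self-similar solutions of parabolic problems goes back to Haraux and Weissler \cite{HW}, see also Germain, Ghoul and Miura \cite{GGM}. The use of a growing self-similar mode is the idea of \cite{JS,Vi}. To pass from the layer to the full system without knowing its spectrum, we use approximate solutions of high order, in the manner of Grenier \cite{Gr}.

\subsection{Organization of the paper}

Section \ref{H} describes the data and the solutions. In Section \ref{N} we state the main results and construct the self-similar profiles. In Section \ref{T} we show that the profiles generate solutions of the full system. Section \ref{C} applies the results to the global weak solutions of \cite{BF,FGKS}.

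\section{Main hypotheses, regular solutions}\label{H}

\subsection{Constitutive relations}

We suppose that $p$ and $e$ are smooth, that $\partial_\vt e>0$, and that Gibbs' equation $\vt Ds=De+pD(1/\vr)$ holds for some entropy $s$. The coefficients $\mu,\kappa,\zeta>0$ and $\eta\ge0$ are smooth functions of $\vt>0$. Our solutions range over a compact set of states $(\vr,\vt)$, and only the constitutive relations near that set matter. We write $a\lesssim b$ if $a\le Cb$ for a constant $C$.

\subsection{Initial data}

Let $\Omega^-\Subset\Omega$ be a domain with smooth connected boundary $\Sigma$, and let $\Omega^+=\Omega\setminus\overline{\Omega^-}$. Near $\Sigma$ we use coordinates $x=y+d\,\nu(y)$, where $y\in\Sigma$ and $\nu$ is the unit normal pointing into $\Omega^+$.

By \emph{sheet data} we mean $(\vr_0,\vu_0,\vB_0,\vt_0)$ with the following properties. The functions $\vr_0,\vt_0$ are smooth and positive on $\overline\Omega$. The fields $\vu_0,\vB_0$ are smooth up to the boundary in each of $\Omega^\pm$, and $\Div\vB_0=0$ in $\mathcal D'(\Omega)$. Near $\partial\Omega$ the data equal $({\rm const},0,0,\vt_B)$. Finally, one of the following holds.
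\begin{enumerate}[(I)]
\item \emph{Current sheet.} The field $\vu_0$ is smooth, and $\vB_0$ has a nowhere vanishing jump on $\Sigma$, necessarily tangential. We set $f=1/\zeta$ and $m=1$.
\item \emph{Vortex sheet.} We have $\vB_0=0$, and $\vu_0$ has a nowhere vanishing tangential jump. We set $f=1/\mu$ and $m=\vr$, and we delete $\vB$ from the system.
\end{enumerate}
We write the jump as $j(y)\tau(y)$, with $j>0$ and $|\tau|=1$, and put
\[
P(y)=\big(\vr_0(y),\vt_0(y),j(y)\big),\qquad c=\vr\,\partial_\vt e,\qquad D_1=\frac\kappa c,\qquad D_2=\frac1{mf}.
\]
Thus $D_1$ is the thermal diffusivity and $D_2$ is the diffusivity of the discontinuous field. The data \eqref{ring} are of type (I) with constant $P$. Exchanging $\vu_0$ and $\vB_0$ gives data of type (II).

\subsection{Regular solutions}

We denote by $W^{2,1}_6$ the space of functions with $w,\nabla w,\nabla^2w,\partial_tw\in L^6$.

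\begin{Definition}\label{D}
A \emph{regular solution} on $(0,T)$ is a quadruple $(\vr,\vu,\vB,\vt)$ such that:
\begin{itemize}
\item $\vr,\vr^{-1},\vt,\vt^{-1},\vu,\vB$ are bounded, and $\vr\in L^\infty(0,T;W^{1,6}(\Omega))$;
\item $(\vu,\vB,\vt)\in W^{2,1}_6((t,T)\times\Omega)$ for every $t>0$;
\item $\nabla(\vu,\vB,\vt)$ belongs to $L^2((0,T)\times\Omega)$ and is pointwise $O(t^{-1/2})$;
\item \eqref{e1}--\eqref{bc} hold almost everywhere, and the initial data are attained in $L^q(\Omega)$ for all $q<\infty$.
\end{itemize}
Sheet data have an \emph{infinite-dimensional family of solutions} if every $g\in C^\infty(\Sigma)$ determines a regular solution with these data, and the solutions for two different $g$ coincide on no interval $(0,t)$.
\end{Definition}

A regular solution satisfies the balances of entropy and of total and ballistic energy as equalities. Indeed, they follow by the chain rule on $[t,T]$, and we may let $t\to0$ because the solution is bounded and its dissipation is integrable. In particular, it is a weak solution in the sense of \cite{BF,FGKS}.

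\section{Non-uniqueness}\label{N}

\begin{Theorem}[Laws of Spitzer type]\label{T1}
Let $p=R\vr\vt$ and $e=c_v\vt$. Let $f$ and $\kappa$ be non-decreasing functions of at most polynomial growth, with
\[
f(\vt)\gtrsim\vt^{s}\quad\text{for }\vt\ge1,\qquad\text{where }s>1.
\]
Fix $\Lambda>2$. In case (I), let $\bar\vr$ be sufficiently large. In case (II), let $c_v$ be sufficiently large and $\bar\vr>0$ arbitrary.

Then there is an open set $\cU\subset(0,\infty)\times(\frac12,\frac32)\times(0,\infty)$, containing a point with first coordinate $\bar\vr$, such that the following holds for all sheet data with $P(\Sigma)\subset\cU$.
\begin{enumerate}[(i)]
\item There are two regular solutions with these data on a common interval $(0,T)$, and
\[
\lim_{t\to0}\vt^{\rm cold}(t,y)<2,\qquad \lim_{t\to0}\vt^{\rm hot}(t,y)>\Lambda\qquad\text{for all }y\in\Sigma .
\]
\item If $P$ is constant on $\Sigma$, there is an infinite-dimensional family of solutions.
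\end{enumerate}
The conclusions persist, with a new $\cU$, if $c,f,\kappa$ are changed by a smooth perturbation that is sufficiently small in $C^2$ on a certain compact set of states.
\end{Theorem}

Case (I) includes \eqref{spitzer}, with arbitrary viscosity. Case (II) concerns fluids of large Prandtl number whose viscosity falls with temperature. The next result needs no monotonicity and no large parameter.

\begin{Theorem}[General laws]\label{T2}
In either case (I) or (II), suppose that $D_1\ne D_2$ at some state $(\bar\vr,\bar\vt)$. Let $\delta>0$. Then there are a smooth positive function $\tilde f$ and numbers $\vt_*,j>0$, with
\[
|\tilde f-f|<\delta,\qquad \tilde f=f\ \text{ outside }(\bar\vt-\delta,\bar\vt+\delta),\qquad |\vt_*-\bar\vt|+j<\delta,
\]
such that, for the fluid with $f$ replaced by $\tilde f$, all sheet data with $P\equiv(\bar\vr,\vt_*,j)$ have an infinite-dimensional family of solutions.
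\end{Theorem}

The rest of this section reduces both theorems to Theorem \ref{T3} below.

\subsection{Self-similar profiles}

Freeze the density and let $b$ be the component of the discontinuous field along $\tau$. The leading terms near $\Sigma$ are
\begin{equation}\label{layer}
m\,\partial_tb=\partial_d\Big(\frac{\partial_db}{f(\vt)}\Big),\qquad
c\,\partial_t\vt=\partial_d\big(\kappa(\vt)\partial_d\vt\big)+\frac{|\partial_db|^2}{f(\vt)} .
\end{equation}
We look for $\vt=\Theta(\xi)$ even and $b=b(\xi)$ odd, where $\xi=d/\sqrt t$. With $G=-\kappa\Theta'$ and $E=b'/f$, we get
\begin{equation}\label{ode}
\Theta'=-\frac G\kappa,\qquad G'=-\frac{c}{2\kappa}\xi G+fE^2,\qquad E'=-\frac m2\xi fE,\qquad b'=fE,
\end{equation}
with the initial condition
\[
(\Theta,G,E,b)(0)=(\vt_c,0,E_0,0),\qquad E_0>0 .
\]
For $\xi>0$ we have $E,G>0$, so $\Theta$ decreases. If $\Theta$ stays away from zero, then $E$ and $G$ decay like a Gaussian. We then set
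\[
\Psi(\vt_c,E_0)=\big(\Theta(\infty),2b(\infty)\big),\qquad J=\det D\Psi,
\]
and call $(\Theta,b)$ a \emph{profile} for $P=(\vr,\Theta(\infty),2b(\infty))$.

In the variational equations of \eqref{ode}, the variation of $\Theta$ appears with Gaussian coefficients, while the variations of $G$ and $E$ are damped at a rate comparable to $\xi$. By Gronwall's lemma the former is bounded and the latter are Gaussian. Higher derivatives follow by induction. Hence $\Psi$ is smooth in $(\vt_c,E_0,\vr)$, and the profile converges to its limits at a Gaussian rate, together with all derivatives in $\xi$ and in these parameters. For the same reason, $\Psi$ changes little in $C^1$ if $c,f,\kappa$ change little in $C^2$. A profile with $J\neq0$ thus extends to a smooth family $P\mapsto(\Theta_P,b_P)$ and persists under such changes.

\subsection{A growing mode}

A \emph{growing mode} of a profile is a non-zero solution $t^\lambda\psi(\xi)$ of the linearization of \eqref{layer}, where $\lambda>0$ and $\psi,\psi',\psi''$ decay faster than any exponential.

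\begin{Lemma}\label{L1}
A profile with $J<0$ has a growing mode.
\end{Lemma}

\begin{proof}
For $\psi=(\psi_\Theta,\psi_b)$ the linearized equation is the case $\theta=1$ of
\begin{equation}\label{eig}
\lambda\psi=D\psi''+\tfrac12\xi\psi'+\theta\,(C_1\psi'+C_0\psi),\qquad \psi_\Theta'(0)=\psi_b(0)=0 .
\end{equation}
Here $D={\rm diag}(D_1,D_2)$ is evaluated on the profile, and $D',C_0,C_1$ are bounded. Let $\Delta_\ell(\lambda,\theta)$ be the determinant of the linear map $(\psi_\Theta(0),\psi_b'(0))\mapsto\psi(\ell)$.

Suppose that $\psi(\ell)=0$, with $\lambda\ge0$ and $0\le\theta\le1$. Multiplying \eqref{eig} by $e^{2k\xi}\psi$, $k\ge0$, gives
\begin{equation}\label{wt}
\int_0^\ell e^{2k\xi}\Big(|\psi'|^2+(\lambda+k\xi)|\psi|^2\Big)\dd\xi\le C(k)\int_0^\ell e^{2k\xi}|\psi|^2\dd\xi,
\end{equation}
uniformly in $\ell,\lambda,\theta$. Taking $k=0$, we find $\lambda_*>0$ such that $\Delta_\ell(\lambda_*,\theta)\ne0$ for all $\ell$ and $\theta$. For $\theta=0$ the equations decouple, and the solutions starting from $(1,0)$ and from $(0,1)$ are positive. Therefore $\Delta_\ell(\lambda_*,1)>0$.

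For $\lambda=0$ and $\theta=1$, equation \eqref{eig} is the variational equation of the profile. Since $b'(0)=f(\vt_c)E_0$, the number $\Delta_\ell(0,1)$ tends to a positive multiple of $J$ as $\ell\to\infty$. For large $\ell$ we thus obtain $\lambda_\ell\in(0,\lambda_*)$ and a solution $\psi_\ell$ with $\psi_\ell(\ell)=0$ and $\|\psi_\ell\|_{L^2}=1$.

By \eqref{wt}, the functions $\psi_\ell$ are bounded in $W^{1,2}$ with every exponential weight. A subsequence converges to a non-zero solution with some $\lambda\ge0$ and the required decay. If $\lambda=0$, this solution yields a non-zero vector in the kernel of $D\Psi$, which is impossible. We extend $\psi$ to $\xi<0$ by parity.
\end{proof}

\subsection{Cold and hot profiles}

\begin{Lemma}\label{L2}
Under the hypotheses of Theorem \ref{T1}, there is $P=(\bar\vr,\vt_*,j)$ with $|\vt_*-1|<\frac12$ that has two profiles. One satisfies $\Theta(0)<2$ and $J>0$. The other satisfies $\Theta(0)>\Lambda$ and $J<0$.
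\end{Lemma}

\begin{proof}
We modify $f$ and $\kappa$ for $\vt<\frac12$ so that they are smooth, non-decreasing and bounded below by a positive constant on the whole real line. Then $\Psi$ is defined for all $(\vt_c,E_0)$. The profiles we find will not enter the modified range.

The number $c=\bar\vr c_v$ is constant, and $\ep=m/c$ is small in both cases. In terms of $r=\sqrt c\,\xi$ and $A=E^2/c$, with $G$ now standing for $-\kappa\partial_r\Theta$, system \eqref{ode} reads
\begin{equation}\label{sc}
G'+\frac r{2\kappa}G=Af,\qquad A'=-\ep rfA,\qquad j=2\int_0^\infty f\sqrt A\dd r .
\end{equation}
We use $(\vt_c,A_0)$ as parameters, where $A_0=A(0)$. This does not alter the sign of $J$. Put
\[
L=\log(1/\ep),\qquad \vt_h=L^{2/(s-1)},\qquad f_h=f(\vt_h),\qquad \kappa_h=\kappa(\vt_h).
\]
Both $f_h$ and $\kappa_h$ are bounded by a power of $L$. We let $A_0\in[A_-,A_+]$, where $A_+=\delta/L$ and $A_-=\delta'/L$. The constants $0<\delta'<\delta$ will be fixed independently of $\ep$.

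Dividing the first equation in \eqref{sc} by $r$ and integrating by parts, we obtain
\begin{equation}\label{drop}
\Theta(r_0)-\Theta(\infty)\le\frac{2G(r_0)}{r_0}+2\int_{r_0}^\infty\frac{Af}r\dd r\qquad\text{for }r_0>0 .
\end{equation}
Since $A\le A_0\exp(-\ep r^2\inf f/2)$, we also have
\begin{equation}\label{log}
\int_1^\infty\frac Ar\dd r\lesssim A_0L\le\delta .
\end{equation}

\medskip\noindent{\bf Step 1: Moderate central temperature.}
If $\vt_c=1$, then $\Theta(\infty)<1$ by monotonicity. If $\vt_c\in\{2,\Lambda\}$, then $G\le A_0f(\Lambda)r$. By \eqref{drop} with $r_0=1$ and \eqref{log}, we get $\vt_c-\Theta(\infty)\le C(\Lambda)\delta$. We fix $\delta$ so small that $\Theta(\infty)>1$ in these two cases, and also $2f(2)\int_1^\infty A/r\dd r\le\frac12$.

\medskip\noindent{\bf Step 2: High central temperature.}
We claim that $\Theta(\infty)<1$ if $\vt_c=\vt_h$. Let $K$ be a primitive of $\kappa$ and let $\Phi=G-r\Theta/2$. Then
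\[
\Phi(0)=0,\qquad \Phi'=Af-\Theta/2,\qquad -K(\Theta)'=G=\Phi+r\Theta/2 .
\]
For small $\ep$ we have $A\ge A_0/2$ when $r^2\le2\kappa_h$. As long as also $\Theta\ge\vt_h/2$, the growth of $f$ gives $Af\gtrsim L\vt_h$. Hence $\Phi'\ge\vt_h$ and $G\ge\Phi\ge\vt_hr$. It follows that $\Theta$ reaches $\vt_h/2$ at some $r_1$ with $r_1^2\le\kappa_h$. On $[0,r_1]$ we have $G\le2\Phi\le2\Phi\Phi'/\vt_h$, so
\[
K(\vt_h)-K(\vt_h/2)\le\Phi(r_1)^2/\vt_h .
\]

Suppose that $\Theta\ge\frac12$ everywhere. Then $G\ge\Phi\ge\Phi(r_1)-\vt_h(r-r_1)/4$ for $r>r_1$. Integrating over an interval of length $4\Phi(r_1)/\vt_h$, we find
\[
K(\vt_h/2)-K(1/2)\ge2\Phi(r_1)^2/\vt_h\ge2\big(K(\vt_h)-K(\vt_h/2)\big).
\]
This contradicts the monotonicity of $\kappa$.

\medskip\noindent{\bf Step 3: Size of the jump.}
Suppose that $\vt_c\le\vt_h$ and $\Theta(\infty)=1$. Let $r_*$ be the smallest $r\ge1$ with $\Theta(r)\le2$. If $r_*>1$, then \eqref{drop} and the choice of $\delta$ give $G(r_*)\ge r_*/4$. On the other hand, \eqref{sc} yields
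\[
G(r)\le A_0f_h\int_0^re^{-(r^2-z^2)/(4\kappa_h)}\dd z\le\frac{4A_0f_h\kappa_h}r .
\]
Thus $r_*$ is bounded by a power of $L$. For $r\ge r_*$ we have $f(1)\le f\le f(2)$. Therefore
\[
A_0\,e^{-\ep f_hr_*^2/2}\,e^{-\ep f(2)r^2/2}\le A(r)\le A_0\,e^{-\ep f(1)r^2/2}.
\]
The interval $[0,r_*]$ contributes at most $2f_hr_*\sqrt{A_0}$ to $j$. For small $\ep$ we conclude that
\begin{equation}\label{jump}
c_1\sqrt{A_0/\ep}\le j\le c_2\sqrt{A_0/\ep},
\end{equation}
where $c_1,c_2>0$ depend only on $f(1)$ and $f(2)$. We fix $\delta'=(c_1/3c_2)^2\delta$ and $j_*=\frac12c_1\sqrt{A_+/\ep}$.

\medskip\noindent{\bf Step 4: Degree.}
Consider the map $(\Theta(\infty)-1,\,j-j_*)$ on the two rectangles
\[
[1,2]\times[A_-,A_+],\qquad [\Lambda,\vt_h]\times[A_-,A_+].
\]
By Steps 1 and 2, its first component changes sign from $-$ to $+$ across the first rectangle, and from $+$ to $-$ across the second. At points where the first component vanishes, \eqref{jump} shows that the second is negative if $A_0=A_-$ and positive if $A_0=A_+$.

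We may therefore deform linearly, without zeros on the boundary, first the second component to $A_0-\frac12(A_-+A_+)$, and then the first to an affine function of $\vt_c$. The degrees are $+1$ and $-1$, respectively. By Sard's theorem there is a regular value $(\vt_*,j)$ close to $(1,j_*)$. It has a preimage with $J>0$ inside the first rectangle and a preimage with $J<0$ inside the second.
\end{proof}

\subsection{Small profiles for modified laws}

\begin{Lemma}\label{L3}
Under the hypotheses of Theorem \ref{T2}, one can choose $\tilde f$, $\vt_*$ and $j$ as stated there so that the modified fluid has a profile for $(\bar\vr,\vt_*,j)$ with $J<0$.
\end{Lemma}

\begin{proof}
Take $\vt_c=\bar\vt$ and $E_0$ small. Then $\Theta-\bar\vt=O(E_0^2)$ and $j=O(E_0)$. Let $\phi$ be a smooth bump function supported in $[-1,1]$, non-decreasing on $[-1,0]$, with $\phi(0)=1$. For $\omega\in R$ and small $\gamma>0$, set
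\[
f_\gamma(\vt)=f(\vt)+\omega\sqrt\gamma\,\phi\Big(\frac{\vt-\bar\vt}\gamma\Big).
\]
As $\gamma\to0$, we have $f_\gamma\to f$ uniformly. Hence the solution of \eqref{ode} for $f_\gamma$, with the same $(\vt_c,E_0)$, converges uniformly to the unperturbed one.

Near $\xi=0$ it satisfies $\Theta_\gamma=\bar\vt-(k+o(1))\xi^2$, where $k=f(\bar\vt)E_0^2/(2\kappa(\bar\vt))$. So the function $(f_\gamma'-f')(\Theta_\gamma(\xi))$ is supported in $\xi\lesssim\sqrt\gamma$ and bounded in $L^1$. Its integral over $\xi>0$ tends to
\[
\omega'=\omega\,k^{-1/2}\int_0^\infty\phi'(-z^2)\dd z ,
\]
which can be any real number. In the limit, the variation of $(\Theta,G,E,b)$ with respect to $\vt_c$ therefore receives the impulse $\omega'(0,E_0^2,0,E_0)$ at $\xi=0$. The variation with respect to $E_0$ receives none. Consequently,
\[
J_\gamma\to J+\omega'J_1 .
\]
Here $J_1$ is the determinant formed by the variations of $(\Theta(\infty),2b(\infty))$ that the unperturbed variational equations produce from the initial vectors $(0,E_0^2,0,E_0)$ and $(0,0,1,0)$. It suffices to show that $J_1\ne0$ for small $E_0$.

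To leading order in $E_0$, the coefficients take their values at $(\bar\vr,\bar\vt)$, and $E=E_0e^{-\xi^2/(4D_2)}$. A unit source at $\xi=z$ in the equation for $G$ lowers $\Theta(\infty)$ by $q(z)/\kappa$, where
\[
q(z)=\int_0^\infty e^{-(w^2+2wz)/(4D_1)}\dd w .
\]
Up to factors $1+o(1)$ in each entry, the two variations are
\[
\Big(-\frac{E_0^2}\kappa\sqrt{\pi D_1},\ 2E_0\Big),\qquad
\Big(-\frac{2E_0f}\kappa\int_0^\infty q(z)e^{-z^2/(2D_2)}\dd z,\ 2f\sqrt{\pi D_2}\Big).
\]
Thus
\[
J_1=\frac{2E_0^2f}\kappa\sqrt{D_1D_2}\,\Big(2Q\big(\sqrt{D_2/D_1}\big)-\pi+o(1)\Big),\qquad
Q(\alpha)=\int_0^\infty\!\!\int_0^\infty e^{-\frac{w^2}4-\frac{\alpha wz}2-\frac{z^2}2}\dd w\dd z .
\]
The function $Q$ is strictly decreasing. Moreover $Q(1)=\pi/2$, since $Q(1)$ is the integral of $e^{-|X|^2/4}$ over a planar sector of angle $\pi/4$. As $D_1\ne D_2$, we get $J_1\neq0$. We choose $E_0$, then $\omega$, and finally $\gamma$.
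\end{proof}

\section{From profiles to solutions}\label{T}

\begin{Theorem}[Solutions with a prescribed profile]\label{T3}
Let $P\mapsto(\Theta_P,b_P)$ be a smooth family of profiles defined near $\bar P$. There is a neighbourhood $\cU$ of $\bar P$ such that all sheet data with $P(\Sigma)\subset\cU$ have a regular solution satisfying
\[
\lim_{t\to0}\vt(t,y)=\Theta_{P(y)}(0)\qquad\text{for }y\in\Sigma .
\]
If $P$ is constant on $\Sigma$ and its profile has a growing mode, then the data have an infinite-dimensional family of solutions.
\end{Theorem}

Theorem \ref{T1} follows from Theorem \ref{T3} and Lemmas \ref{L1} and \ref{L2}, because the inequalities in Lemma \ref{L2} are open conditions. Theorem \ref{T2} follows from Theorem \ref{T3} and Lemmas \ref{L1} and \ref{L3}. We now prove Theorem \ref{T3}.

\subsection{Lagrangian formulation}

In case (I) we temporarily replace \eqref{e3} by the parabolic problem
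\begin{equation}\label{ext}
\partial_t\vB+\Curl(\vB\times\vu)+\Curl(\zeta\Curl\vB)=\nabla(\zeta\,\Div\vB),\qquad \Div\vB|_{\partial\Omega}=0 .
\end{equation}
Let $X(t,x)$ be the flow of $\vu$. Our unknown is $V=(\vu,\vB,\vt)\circ X$, with components $V_u,V_B,V_\vt$. Then
\[
F=\nabla X=\mathbb I+\cI V,\qquad \cI V=\int_0^t\nabla V_u\dd t',\qquad \vr\circ X=\frac{\vr_0}{\det F} .
\]
We write $h=\sqrt t$ throughout. The system becomes
\begin{equation}\label{lag}
\cN(V):=h^2\partial_tV-\cG\big(x,h,F,V,h\nabla V;\ h^2\nabla^2V,\ h\nabla F\big)=0 .
\end{equation}
The function $\cG$ is smooth in its first group of arguments, and \emph{affine} in the two arguments after the semicolon. When the arguments $h$ and $h\nabla F$ are set to zero and $F=\mathbb I$, only the principal part is left. It is $h^2$ times
\begin{equation}\label{pp}
\Big(\frac{\Div\mathbb S}{\vr_0},\quad \nabla(\zeta\,\Div\vB)-\Curl(\zeta\Curl\vB),\quad
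\frac{\Div(\kappa\nabla\vt)+\mathbb S:\nabla\vu+\zeta|\Curl\vB|^2}{c}\Big).
\end{equation}

Freezing $x=y\in\Sigma$ in this principal part and replacing $\nabla$ by $\nu(y)\partial_d$ gives the \emph{layer system}. It contains \eqref{layer} as an invariant subsystem. It is solved by $W(y,d/h)$, defined as follows. The temperature is $\Theta_{P(y)}$. The discontinuous field is the mean of its two traces plus $b_{P(y)}\tau(y)$. The remaining field equals its initial value at $y$.

Let $\cL_y$ be the linearization of the layer system at $W$. It has the form
\[
\cL_yw=h^2\partial_tw-D(\xi)\,h^2\partial_d^2w-C_1(\xi)\,h\partial_dw-C_0(\xi)w .
\]
In the frame $(\nu,\tau,\nu\times\tau)$ the coefficients depend on $y$ only through $P(y)$, and $D$ is diagonal and uniformly positive. The coefficients are bounded together with all their derivatives.

Let $V_0^\pm$ be smooth extensions to $\overline\Omega$ of the data on $\Omega^\pm$. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[1,\infty)$. For small $t$ we write $\chi_+=\chi(d/h)$ and $\chi_-=1-\chi_+$, both extended as locally constant functions away from $\Sigma$. Our first approximation is
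\begin{equation}\label{V0}
V^0=\sum_\pm\chi_\pm V_0^\pm(x)+\Big[W(y,d/h)-\sum_\pm\chi_\pm V_0^\pm(y)\Big].
\end{equation}
Here and below, functions of $(t,y,d)$ are multiplied by a fixed cut-off in $d$ when regarded as functions on $\Omega$. We denote by $\cL$ the linearization at $V^0$ of $h^2\partial_tV$ minus the principal part of $\cG$.

\subsection{Scale invariant norms}

Let $h_n=2^{-n}$, $I_n=(h_{n+1}^2,h_n^2)$ and $T=h_{n_0}^2$. For functions on $(0,T)\times\Omega$ and $a\ge0$, define
\begin{align*}
[H]_a&=\sup_{n\ge n_0,\ x_0\in\Omega}h_n^{-a}\Big(h_n^{-5}\int_{I_n}\int_{\Omega\cap B(x_0,h_n)}|H|^6\dd x\dd t\Big)^{1/6},\\
\|w\|_a&=[w]_a+[h\nabla w]_a+[h^2\nabla^2w]_a+[h^2\partial_tw]_a .
\end{align*}
We call $a$ the \emph{order}. The parabolic Sobolev embedding on rescaled cylinders, and Minkowski's inequality summed over the earlier intervals $I_n$, give
\begin{equation}\label{emb}
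|w|+h|\nabla w|+h^{-1}|\cI w|\lesssim h^a\|w\|_a,\qquad [h\nabla\cI w]_{a+1}\lesssim\|w\|_a\qquad\text{for }a>0 .
\end{equation}

For functions of $(t,d)$ and $k\ge1$, we use the weighted norms
\[
[H]_{a,k}=\sup_n h_n^{-a}\Big(h_n^{-3}\int_{I_n}\int_R e^{6k|d|/h_n}|H|^6\dd d\dd t\Big)^{1/6},
\]
and we define $\|w\|_{a,k}$ accordingly. Let $\cF^a$ and $\cE^a$ consist of the functions of $(t,y,d)$ that are smooth in $y$ with respect to all the norms $[\,\cdot\,]_{a,k}$ and $\|\cdot\|_{a,k}$, $k\geq 1$, respectively. These \emph{layer classes} have the following immediate properties.
\begin{itemize}
\item After the cut-off, their elements have finite norms $[\,\cdot\,]_a$ and $\|\cdot\|_a$. The cut-off changes them by terms of arbitrarily high order.
\item The bounds \eqref{emb} hold for them with exponential weights and for all $y$-derivatives.
\item Derivatives in $y$ preserve the order, and multiplication by $d$ raises it by one. Hence replacing $\nabla$ by $\nu\partial_d$ in $h\nabla w$ or $h^2\nabla^2w$ causes an error of one order higher.
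\end{itemize}

For $V^0$ we have
\[
h|\nabla V^0|\lesssim h+e^{-|\xi|},\qquad h^2|\nabla^2V^0|\lesssim h^2+e^{-|\xi|}.
\]
Integrating in time, we get
\begin{equation}\label{F0}
|\cI V^0|\lesssim h,\qquad |\nabla\cI V^0|\lesssim 1+(1+|\log|\xi||)\,e^{-|\xi|},
\end{equation}
and likewise for $y$-derivatives. So $\cI V^0$ has order one pointwise, and $h\nabla\cI V^0$ has order one in $L^6$.

\begin{Lemma}\label{L4}
Let $0<\sigma\le\min\{a,1\}$ and $V=V^0+v$, and let $T$ be small.
\begin{enumerate}[(a)]
\item If $\|v\|_\sigma$ and $\|w\|_\sigma$ are bounded, then $[\cN(V+w)-\cN(V)-\cL w]_{a+\sigma}\lesssim\|w\|_a$.
\item Suppose that $v-\sum_\pm\chi_\pm v^\pm\in\cE^\sigma$, where $v^\pm$ are smooth and vanish at $t=0$. If $w\in\cE^a$, then $\cN(V+w)-\cN(V)-\cL_yw\in\cF^{a+\sigma}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We write the increment of $\cG$ as the integral of its differential along the segment from $V$ to $V+w$. By \eqref{emb} and \eqref{F0}, the arguments on this segment differ from
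\[
(x,0,\mathbb I,V^0,h\nabla V^0;\ h^2\nabla^2V^0,0)
\]
by terms of order $\sigma$. This holds pointwise for the first group of arguments and in $L^6$ for the second. The increments of $V,h\nabla V,h^2\nabla^2V$ have order $a$, and those of $F,h\nabla F$ have order $a+1$. Since $\cG$ is affine in the second group, each product contains at most one factor that is controlled only in $L^6$. This proves (a).

In (b), every term contains a factor derived from $w$, which carries the exponential weights. By Leibniz' rule, $y$-derivatives produce terms of the same kind. Finally, we replace $x$ by $y$, $V^0$ by $W$, and $\nabla$ by $\nu\partial_d$. Each replacement causes an error of order $a+1$.
\end{proof}

\subsection{Solving the linear layer equation}

\begin{Lemma}\label{L5}
There is a neighbourhood $\cU$ of $\bar P$ with the following property. If $P(\Sigma)\subset\cU$, then every interval of length $\frac14$ in $[\frac12,\infty)$ contains a number $a$ for which
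\begin{equation}\label{onto}
\text{for every }H\in\cF^a\text{ there is }w\in\cE^a\text{ with }\cL_yw=H .
\end{equation}
If $P$ is constant on $\Sigma$, then \eqref{onto} holds for all but finitely many $a>0$.
\end{Lemma}

\begin{proof}
Fix $y$. After parabolic rescaling, the equation is the same on every interval $I_n$. It has maximal $L^6$ regularity with any weight $e^{k|d|}$, because conjugation by $\cosh kd$ only adds bounded terms of lower order.

Let $\mathcal T$ be the trace space $W^{5/3,6}(R)$ in the variable $\xi$, with weight $e^{|\xi|}$. Let $\cM_P:\mathcal T\to\mathcal T$ send the value of a solution of $\cL_yw=0$ at the left end of $I_n$ to its value at the right end. This operator does not depend on $n$, and it is norm continuous in $P$. It is also \emph{compact}. Indeed, it is smoothing, and since $h$ doubles across $I_n$, the weight $e^{|\xi|}$ turns into $e^{2|\xi|}$.

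Call $a>0$ regular for $P$ if $\cM_P$ has no eigenvalue of modulus $2^a$. All but finitely many $a>0$ are regular for $\bar P$. By upper semicontinuity of the spectrum, we can choose $\cU$ so that every interval in the statement contains an $a$ that is regular for all $P\in\cU$. It remains to prove \eqref{onto} when $a$ is regular for all $P(y)$.

The values $z_n\in\mathcal T$ of a solution at the times $h_n^2$ must satisfy
\[
z_n=\cM_Pz_{n+1}+g_n ,
\]
where $g_n$ is the Duhamel term on $I_n$, so that $\|g_n\|\lesssim2^{-an}[H]_{a,1}$. Let $\Pi_-$ and $\Pi_+$ be the spectral projections of $\cM_P$ inside and outside the circle of radius $2^a$. Then
\[
z_n=\sum_{i\ge0}\cM_P^{i}\Pi_-g_{n+i}-\sum_{i=1}^n\cM_P^{-i}\Pi_+g_{n-i}
\]
is a solution, and $\|z_n\|\lesssim2^{-an}[H]_{a,1}$. Thus $\cL_y$ has a bounded right inverse for the norms with $k=1$.

The operator $\cL_y$ is smooth in $y$ for these norms. A Neumann series therefore gives right inverses that are locally smooth in $y$, and we combine them by a partition of unity on $\Sigma$.

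Finally, suppose that $\|w\|_{a,k}$ is finite. The weight on $I_{n+1}$ is $e^{k|d|/h_{n+1}}=e^{2k|d|/h_n}$. Solving across $I_n$ with this weight shows that $\|w\|_{a,2k}$ is finite. Hence $w$ has all the weights. The same follows for its $y$-derivatives by differentiating the equation and using induction.
\end{proof}

\subsection{Approximate solutions}

Let $N>1$ be given. We construct $V^{\rm app}$ with
\begin{equation}\label{app}
[\cN(V^{\rm app})]_{N+1}<\infty,\qquad \|V^{\rm app}-V^0\|_\sigma<\infty\quad\text{for some }\sigma>0 .
\end{equation}
The time $T$ will be reduced finitely many times.

\medskip\noindent{\bf Step 1: Outer expansion.}
Equation \eqref{lag} determines recursively all time derivatives at $t=0$ of a smooth solution with initial value $V_0^\pm$. Let $V^\pm$ be the corresponding Taylor polynomials in $t$, of degree so high that $\cN(V^\pm)=O(h^{N+1})$. Near $\partial\Omega$ we have $V^+=(0,0,\vt_B)$. Set
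\[
V^1=V^0+\sum_\pm\chi_\pm(V^\pm-V_0^\pm),\qquad H=\cN(V^1)-\sum_\pm\chi_\pm\cN(V^\pm).
\]

For $\pm\xi\ge1$, the difference $V^1-V^\pm$ is the Gaussian tail of the profile. The term $\cI(V^1-V^\pm)$ decays in the same way, since $|d|/\sqrt{t'}\ge|\xi|$ for $t'\le t$. Hence $H\in\cF^0$.

On the other hand, $W$ solves the layer system. By \eqref{F0} and Taylor's formula in $d$, the function $H$ and its $y$-derivatives have order one, up to polynomial growth in $\xi$. Interpolating between these two bounds, we get $H\in\cF^{7/8}$.

\medskip\noindent{\bf Step 2: Layer corrections.}
Suppose that $V$ is as in Lemma \ref{L4}(b), with $\sigma=\frac12$. Suppose also that $\cN(V)$ equals some $H\in\cF^{a'}$, $a'\ge\frac78$, up to a term of order $N+1$. By Lemma \ref{L5} we find $a\in[a'-\frac14,a']$ and $w\in\cE^a$ with $\cL_yw=-H$. By Lemma \ref{L4}(b), the function $V+w$ has the same properties as $V$, with $a'$ replaced by $a+\frac12\ge a'+\frac14$. After finitely many steps we obtain \eqref{app}.

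\medskip\noindent{\bf Step 3: Adding the growing mode.}
Suppose that $P$ is constant and that $t^\lambda\psi$ is a growing mode. Let $\psi(y,\xi)$ be the vector with temperature component $\psi_\Theta$, with component $\psi_b\,\tau(y)$ in the discontinuous field, and with the other components zero. For $g\in C^\infty(\Sigma)$, put
\[
w_g=g(y)\,t^\lambda\psi(y,\xi)\in\cE^{2\lambda}.
\]
Then $\cL_yw_g=0$. Let $\sigma=\min\{2\lambda,\frac12\}$. By Lemma \ref{L4}(b), adding $w_g$ to $V^{\rm app}$ creates an error in $\cF^{2\lambda+\sigma}$. We remove it as in Step 2, now choosing $a\in[a'-\sigma/2,a']$. This yields $V_g^{\rm app}$ satisfying \eqref{app}, with
\begin{equation}\label{fam}
V^{\rm app}_g=V^{\rm app}+g(y)\,t^\lambda\psi(y,\xi)+O(h^{2\lambda+\sigma/2}).
\end{equation}

\subsection{The remainder}

For a function $\Gamma$ on $(0,T)\times\partial\Omega$, we define $\langle\Gamma\rangle_a$ as follows. Restrict $\Gamma$ to
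\[
(h_{n+2}^2,h_n^2)\times\big(\partial\Omega\cap B(x_0,h_n)\big),\qquad x_0\in\partial\Omega,
\]
and rescale this set to unit size. Take the norm in the parabolic trace space $W_6^{5/6,5/12}$, multiply by $h_n^{-a}$, and take the supremum over $n$ and $x_0$. This trace space is an algebra, and it contains the traces of $h\nabla w$ and $\cI w$. By \eqref{emb},
\begin{equation}\label{tr}
\langle h\nabla w\rangle_a+\langle\cI w\rangle_{a+1}\lesssim\|w\|_a\qquad\text{for }a>0 .
\end{equation}

\begin{Lemma}\label{L6}
There is $N_0$, depending on $V^0$ but not on $T$, such that for $N\ge N_0$ the problem
\[
\cL w=H,\qquad w_u=0,\quad w_\vt=0,\quad w_B\times\vn=0,\quad h\,\Div w_B=\Gamma\quad\text{on }\partial\Omega
\]
has a unique solution with $\|w\|_N<\infty$. It satisfies $\|w\|_N\lesssim[H]_N+\langle\Gamma\rangle_N$, uniformly in $T$.
\end{Lemma}

\begin{proof}
Rescale $(h_{n+2}^2,h_n^2)\times\Omega$ by $h_n$. The coefficients become bounded and Lipschitz, and the boundary becomes smooth, all uniformly in $n$. The second order part is block diagonal. It consists of a Lam\'e operator and a scalar Laplacian with Dirichlet conditions, and of a vector Laplacian with $w_B\times\vn$ and $\Div w_B$ prescribed. These problems satisfy the complementing condition.

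We use the standard $L^6$ theory of such systems \cite{So,DHP}. For zero initial data the problem is uniquely solvable. The $W^{2,1}_6$ norm of the solution on a unit cylinder is bounded by the norms of the data and the $L^6$ norm of the solution on the doubled cylinder. Taking the supremum over cylinders, we remove the last term by iterating over short time intervals.

Let $S_n$ be the supremum over $x_0$ of the rescaled $W^{2,1}_6$ norms of $w$ on $I_n\times(\Omega\cap B(x_0,h_n))$. We apply the estimate to $w$ multiplied by a cut-off in time that vanishes near $h_{n+2}^2$ and equals one on $I_n$. This gives
\[
S_n\le C_*S_{n+1}+C\,h_n^N\big([H]_N+\langle\Gamma\rangle_N\big),
\]
where $C_*$ is independent of $n$ and $N$. If $2^N\ge2C_*$, we get the asserted bound and uniqueness. For existence, we cut off $H$ and $\Gamma$ near $t=0$, solve with zero initial data, and pass to a weak limit.
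\end{proof}

We now fix $N\ge\max\{N_0,2\}$. In the situation of Step 3 we also require $N>2\lambda+1$. We look for $V=V^{\rm app}+w$, or $V=V_g^{\rm app}+w$, and we write the argument for the first choice.

Near $\partial\Omega$ we have $V^{\rm app}=(0,0,\vt_B)$ and $F=\mathbb I+\cI w$. The equations and the boundary conditions therefore take the form of Lemma \ref{L6}, with
\begin{align*}
H(w)&=-\cN(V^{\rm app})-\big(\cN(V^{\rm app}+w)-\cN(V^{\rm app})-\cL w\big),\\
\Gamma(w)&={\rm tr}\big(h\nabla w_B\,(\mathbb I-F^{-1})\big).
\end{align*}
By \eqref{app}, $[H(0)]_N\lesssim T^{1/2}$. By Lemma \ref{L4}(a) and \eqref{tr},
\[
[H(w)-H(w')]_N+\langle\Gamma(w)-\Gamma(w')\rangle_N\lesssim T^{\sigma/2}\|w-w'\|_N
\]
whenever $\|w\|_N,\|w'\|_N\le1$. For small $T$, the contraction principle gives a solution with $\|w\|_N\le1$.

\subsection{Proof of Theorem \ref{T3}}

We have $|F-\mathbb I|\lesssim h$, and $X$ is the identity on $\partial\Omega$. Hence $X(t,\cdot)$ is a $C^1$ diffeomorphism of $\overline\Omega$ for small $t$. By \eqref{emb}, \eqref{F0} and Minkowski's inequality in time, $F$ is bounded in $W^{1,6}(\Omega)$. Moreover,
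\[
|V-V^0|\lesssim h^\sigma,\qquad |\nabla V|\lesssim1+h^{-1}e^{-|d|/h}.
\]
In particular, $\nabla V\in L^2((0,T)\times\Omega)$. Returning to Eulerian variables, we obtain all the properties in Definition \ref{D}, except that so far \eqref{ext} holds in place of \eqref{e3}.

Let $\varphi(t)\in W^{1,2}_0(\Omega)$ solve $-\Delta\varphi=\Div\vB(t)$. Testing \eqref{ext} with $\nabla\varphi$ gives
\[
\frac12\frac{\rm d}{{\rm d}t}\int_\Omega|\nabla\varphi|^2\dd x=-\int_\Omega\zeta\,|\Div\vB|^2\dd x\le0 .
\]
As $t\to0$, we have $\vB(t)\to\vB_0$ in $L^2$, and $\Div\vB_0=0$. Thus $\nabla\varphi(t)\to0$ in $L^2$, so $\varphi\equiv0$ and $\Div\vB=0$. We have constructed a regular solution.

Since $|X(t,y)-y|\lesssim t$ and $|\nabla\vt|\lesssim t^{-1/2}$, we have
\[
\vt(t,y)=V_\vt(t,y)+O(h)\to\Theta_{P(y)}(0)\qquad\text{as }t\to0 .
\]

Finally, suppose that the solutions built from $g$ and $g'$ coincide on some interval $(0,t)$. Their common velocity belongs to $L^1(0,t;W^{1,\infty})$, so their flows coincide, and so do their Lagrangian forms. By \eqref{fam} and $N>2\lambda+1$, we get $(g-g')\psi=0$. Hence $g=g'$. \qed

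\section{Concluding discussion, applications}\label{C}

\subsection{Global weak solutions}

The theory in \cite{BF,FGKS} uses the equations of state
\[
p=\vt^{5/2}\,\Pi(\vr\vt^{-3/2})+\frac{a_R}3\vt^4,\qquad
\vr e=\frac32\vt^{5/2}\,\Pi(\vr\vt^{-3/2})+a_R\vt^4,\qquad a_R>0 .
\]
Here $\Pi\in C^1$ satisfies $\Pi(0)=0$, $\Pi'>0$, $\frac53\Pi-Z\Pi'>0$ and $Z^{-5/3}\Pi(Z)\to p_\infty>0$ as $Z\to\infty$. The associated entropy obeys the Third law of thermodynamics. The coefficients $\mu$ and $\zeta$ are comparable to $1+\vt$ and have bounded derivatives, $0\le\eta\lesssim1+\vt$, and $\kappa$ is comparable to $1+\vt^\beta$ with $\beta>6$.

We call such constitutive relations \emph{admissible}. For them, problem \eqref{e1}--\eqref{bc} has a global weak solution for any data of finite energy, see \cite{FGKS}, and \cite{CF} for the case $\vB=0$.

\begin{Corollary}[Non-uniqueness of global weak solutions]\label{C1}
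Let $\Omega\subset R^3$ be any smooth bounded domain.
\begin{enumerate}[(i)]
\item There are admissible constitutive relations, and constants $\bar\vr,\vt_B,j$, for which the data \eqref{ring} have a family of distinct global weak solutions indexed by $g\in C^\infty(\Sigma)$. For small times, Spitzer's laws \eqref{spitzer} hold on the range of these solutions.
\item Take any admissible relations that are smooth near a state where $D_1\ne D_2$. After an arbitrarily small uniform change of $\zeta$, which keeps them admissible, the data \eqref{ring} have such a family for suitable $\bar\vr,\vt_B$ and arbitrarily small $j$.
\item Statement (ii) also holds for the Navier--Stokes--Fourier system, with $\mu$ in place of $\zeta$ and with $\vu_0=j\,1_{\Omega^-}{\bf e}_\varphi$.
\end{enumerate}
\end{Corollary}

\begin{proof}
For (i), we apply Theorem \ref{T1} with \eqref{spitzer} and $c_v=3R/2$. We take
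\[
\Pi(Z)=RZ\quad\text{for }Z\le Z_0,\qquad
\Pi(Z)=R\Big(\tfrac35Z_0^{-2/3}Z^{5/3}+\tfrac25Z_0\Big)\quad\text{for }Z\ge Z_0 .
\]
This function is admissible. If $Z_0$ is large, then $c=c_v\vr+4a_R\vt^3$ near the range of the profiles. For small $a_R$, this is a perturbation allowed in Theorem \ref{T1}. Outside a compact interval of temperatures, we redefine $\zeta$ and $\kappa$ so that they become admissible. Theorem \ref{T1}(ii) now gives a family of regular solutions. In (ii) and (iii) such a family is given by Theorem \ref{T2}.

We continue each regular solution from a small positive time by a global weak solution. The integral identities and inequalities that define weak solutions are additive in time, so the result is a global weak solution.
\end{proof}

All these solutions enter the absorbing set of \cite{BF}. However, their states at small positive times are not determined by the data. The description of the dynamics by trajectories, adopted in \cite{BF}, therefore cannot be replaced by a solution semigroup containing all weak solutions.

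\subsection{Selection criteria and weak--strong uniqueness}

Uniqueness is not restored by requiring bounded density, temperature and velocity, absence of vacuum, $\vu\in L^1(0,T;W^{1,\infty})$, or equality in the energy and entropy balances. All our solutions have these properties up to their existence time $T$.

Nor is it enough to require that a solution be a limit of strong solutions whose data converge in the energy norm. Each of our solutions is the limit of its own time shifts, and these are strong up to the initial time.

Weak--strong uniqueness \cite{FN,FGKS} assumes that the reference solution is regular up to $t=0$. Our solutions satisfy
\[
\|\nabla(\vu,\vB,\vt)(t)\|_{L^\infty}^2\lesssim t^{-1},
\]
which misses integrability in time only by a logarithm. A bound of this form is therefore not sufficient for uniqueness.

\subsection{Scope of the results}

The mechanism needs a viscosity or a resistivity that depends on the temperature, and it needs a discontinuity in the data. We make no claim about barotropic flows, about constant transport coefficients, or about smooth initial data. For a specific increasing law such as $\mu=1+\vt$, Theorem \ref{T2} gives non-uniqueness only after a modification that is uniformly small but has a large derivative. For any given fluid, Lemma \ref{L1} and Theorem \ref{T3} provide a sufficient condition for non-uniqueness that involves only an ordinary differential equation: the existence of a solution of \eqref{ode} with $J<0$.

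\end{document}
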